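\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\cI}{\mathscr{I}}
\newcommand{\cY}{\mathscr{Y}}
\newcommand{\cZ}{\mathscr{Z}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cR}{\mathscr{R}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\sq}{\mathsf{q}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sm}{\mathsf{m}}
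\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Random Hermitian metrics and quantum WZNW model]{Random Hermitian metrics, quantum WZNW model, and moduli of parabolic bundles on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Correlation functions of the non-compact Wess--Zumino--Novikov--Witten model with target $\mathrm{SL}(r,\CC)/\mathrm{SU}(r)$ on the Riemann sphere are constructed for every rank $r$ and every sufficiently large real level. They are positive measures on a product of flag varieties, defined by a random Cholesky decomposition. It is proved that they are locally finite on the locus of stable parabolic bundles, descend to the moduli space, are conformally covariant, and satisfy the Knizhnik--Zamolodchikov equations. Their classical limit is also determined. Up to a normalizing constant they are asymptotic to $e^{-\kappa\cI}$ times a smooth positive density, where $\kappa$ is the shifted level and $\cI$ is the regularized critical value of the WZNW action with sources. In the same limit the mean of the quantum Hermitian metric tends to the Mehta--Seshadri metric.
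\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Polyakov observed that the uniformization of Riemann surfaces should be the classical limit of a conformal field theory. If the correlation functions of the Liouville model obey the Ward identities of \cite{BPZ84} and are dominated by the hyperbolic metric, then the critical value of the Liouville action has to generate the accessory parameters. Zograf and Takhtajan \cite{ZT87} proved this consequence by classical means. The quantum half of the picture came about thirty years later, when the Liouville correlation functions were constructed \cite{DKRV16}, shown to satisfy the expected differential equations \cite{KRV19}, and shown to have the expected classical limit \cite{LRV22}.

For vector bundles the hyperbolic metric is replaced by the flat Hermitian metric of Mehta and Seshadri \cite{MS80}, and the Liouville model by the non-compact Wess--Zumino--Novikov--Witten (WZNW) model \cite{GK89,Gaw92}, whose field is a positive Hermitian $r\times r$ matrix. The classical half of this picture is due to Meneses and Takhtajan \cite{MT21}. They defined the regularized critical value $\cS$ of the WZNW action for stable parabolic bundles on $\CC\PP^1$, and showed that its differential is given by the unitary logarithmic connection. On the quantum side, Guillarmou, Kupiainen and Rhodes \cite{GKR25} constructed the path integral for $r=2$ and proved its correspondence with the Liouville model. We refer to \cite{GT24} for the role of these correlation functions in the analytic Langlands program, and to \cite{Bav26} for related measures attached to loop groups. To our knowledge, the correlation functions had not been constructed for $r\geq3$, and their classical limit had not been established in any rank.

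In this paper we prove the quantum half for all $r$. Let $G=\mathrm{SL}(r,\CC)$, and let $W_1,\dots,W_n$ be the diagonal matrices of parabolic weights at the marked points $z_1,\dots,z_n$. We write a Hermitian metric as $h=(U^{-1})^*e^{\varphi}U^{-1}$, with $\varphi$ diagonal and $U$ unipotent. In the quantum model of level $\kappa+r$, the field $\varphi$ is a Gaussian free field, and $U$ solves a $\bar\partial$-equation driven by white noises whose intensities are multiplicative chaos measures of $\varphi$. The matrices $U(z_i)$ determine a random parabolic structure. After integration over zero modes, its law becomes a measure $\cZ$ on the product of $n$ flag varieties, with values in a line bundle. This is the correlation function of primary fields with weights $\lambda_i=-\kappa W_i$.

The definition shows only the symmetry under a Borel subgroup, and the finiteness of $\cZ$ is not evident, since it involves moments of order $\kappa$ of heavy-tailed random variables. Theorem \ref{main1} asserts that for large $\kappa$ the measure $\cZ$ is locally finite at every \emph{stable} parabolic structure, is $G$-invariant and conformally covariant, and satisfies the Knizhnik--Zamolodchikov equations \cite{KZ84}
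\[
\kappa\,\frac{\partial\cZ}{\partial z_i}+\sum_{j\neq i}\frac{\Omega_{ij}}{z_i-z_j}\,\cZ=0 .
\]
The level and the weights need not be integral or rational, and every chamber of parabolic weights is allowed.

Theorem \ref{main2} gives the classical limit. Let $\cN_0$ be the moduli space of stable parabolic structures on the trivial bundle. Then, weakly on $\cN_0$ and locally uniformly in the marked points,
\[
\cZ=C_\kappa\,e^{-\kappa\cI}\,(\mu+o(1)),\qquad \cI=\frac{1}{2\pi}\cS+\sum_{i,p}\alpha_{ip}\log\|\cdot\|^2_{ip},
\]
as $\kappa\to\infty$. Here $\alpha_{ip}$ are the parabolic weights, $\|\cdot\|_{ip}$ are the natural metrics on the tautological line bundles, $C_\kappa$ is a constant, and $\mu$ is a smooth positive density. Moreover, the normalized insertion of the quantum field $h^{-1}$ converges to the inverse of the Mehta--Seshadri metric. A large deviation principle with rate function $\cI$ follows (Corollary \ref{cor}). We do not compute $C_\kappa$ or express $\mu$ through a determinant, and we do not treat small levels or higher genus.

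The proofs use several known ideas. The Gaussian form of the action in Cholesky coordinates goes back to \cite{GK89,FGK91}, and for $r=2$ our fields are those of \cite{GKR25}. Finiteness is deduced from the square integrability of the forms attached to conformal blocks. At integer level this was discovered by Ramadas \cite{Ram09} and Belkale \cite{Bel12}, and we prove the quantitative version at real level that we need. The algebra behind the differential equations is that of Schechtman and Varchenko \cite{SV91}, and the use of Gaussian integration by parts follows \cite{KRV19}. The classical limit is not obtained by expanding the path integral about a critical point. We show instead that the differential equation for the field $h^{-1}$, together with the \emph{positivity} of this field, implies a Harnack inequality for $e^{\kappa\cI}\cZ$ which is uniform in $\kappa$.

Section \ref{classical} recalls the classical action and computes its variation. In Section \ref{quantum} we define the correlation functions and estimate them from above and below. Section \ref{ward} contains the Ward identities, and Theorems \ref{main1} and \ref{main2} are stated and proved in Section \ref{main}.

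\section{Parabolic bundles and the classical action}\label{classical}

\subsection{Parabolic bundles}
Let $B=TN$ and $B_-=TN_-$ be the upper and lower triangular subgroups of $G$. Let $\mathfrak a$ be the space of real traceless diagonal matrices, with $(\lambda,\lambda')=\tr\lambda\lambda'$. The simple roots are $\gamma_a=E_{aa}-E_{a+1,a+1}$, and $\rho\in\mathfrak a$ is defined by $(\rho,\gamma_a)=1$. For a triangular matrix $b$ put $|b|^{\lambda}=\prod_p|b_{pp}|^{\lambda_{pp}}$. If $F$ is a function on $G^n$ and $t\in\mathfrak{sl}(r,\CC)$, then $t^{(i)}F$ is the holomorphic derivative of $F(\dots,e^{\vep t}g_i,\dots)$ at $\vep=0$. With dual bases $t_c,t^c$ for the trace form, put $\Omega_{ij}=\sum_c t_c^{(i)}t^{c\,(j)}$.

Fix $n\geq3$ and matrices $W_i=\diag(\alpha_{i1},\dots,\alpha_{ir})\in\mathfrak a$ with
\[
\alpha_{i1}<\dots<\alpha_{ir}<\alpha_{i1}+1 .
\]
Let $\eta>0$ be smaller than all the gaps in these inequalities. The marked points are distinct points $z_1,\dots,z_{n-1}\in\CC$ and $z_n=\infty$, with local coordinates $\zeta_i=z-z_i$ and $\zeta_n=1/z$. Their complement is denoted by $X_0$.

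An element $g_i\in G$ defines a flag at $z_i$ in the trivial bundle of rank $r$. Its $p$-th subspace is spanned by the columns $p,\dots,r$ of $g_i$ and carries the weight $\alpha_{ip}$. The flags are \emph{stable} if every proper subbundle has negative parabolic degree. Stable flags form a Zariski open set $\cY\subset(G/B_-)^n$, which we assume to be nonempty. It is a principal $\mathrm{PGL}(r,\CC)$-bundle over a connected complex manifold $\cN_0$. This is the dense open part of the moduli space on which the underlying bundle is trivial, and it is the regular locus of \cite{MT21}. We also use the slice
\[
Y=\{x\in N^{n-1}:\ (x_1,\dots,x_{n-1},1)\ \text{is stable}\}.
\]
It maps onto $\cN_0$ with connected fibers, and $T$ acts on it properly by conjugation.

By the Mehta--Seshadri theorem \cite{MS80}, stable flags determine a unique Hermitian metric $h$ on $X_0$ with $\det h=1$ such that $\bar\partial(h^{-1}\partial h)=0$ and
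\begin{equation}\label{MS}
h=G_i^*\,|\zeta_i|^{2W_i}\,G_i\quad\text{near } z_i,\qquad C_i:=G_i(z_i)^{-1}\in g_iB_-,
\end{equation}
with $G_i$ holomorphic. These data depend smoothly on the flags and on the marked points, and $C_i$ is unique up to a diagonal unitary factor. The connection
\[
A\,dz=h^{-1}\partial h=\sum_{i<n}\frac{A_i\,dz}{z-z_i},\qquad A_i=C_iW_iC_i^{-1},\qquad\sum_{i\le n}A_i=0,
\]
has irreducible unitary monodromy. The theorem also shows that the assumption $\cY\ne\emptyset$ does not depend on the marked points.

\subsection{The action and its variation}
Let $x\in Y$, and write $h=(U^{-1})^*e^\varphi U^{-1}$ with $\varphi\in\mathfrak a$ and $U\in N$. In these coordinates the WZNW action on $X_\delta=X_0\setminus\bigcup_i\{|\zeta_i|<\delta\}$ is
\[
S_\delta[h]=\iint_{X_\delta}\Big(\|\varphi_z\|^2+2\big\|e^{\varphi/2}U^{-1}U_{\bar z}\,e^{-\varphi/2}\big\|^2\Big)d^2z,
\]
and its Euler--Lagrange equation is $\bar\partial(h^{-1}\partial h)=0$; see \cite[Section 4]{MT21}.

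Near $z_i$ we factor $G_i=L_iN_i^{-1}$, with $L_i\in B_-$ and $N_i\in N$ holomorphic and $N_i(z_i)=x_i$. The matrix $|\zeta_i|^{W_i}L_i|\zeta_i|^{-W_i}$ is diagonal up to $O(|\zeta_i|^\eta)$. Therefore
\begin{equation}\label{asymp}
\varphi=2W_i\log|\zeta_i|+\varphi_i+O(|\zeta_i|^\eta),\qquad U=N_i\,|\zeta_i|^{-W_i}\big(1+O(|\zeta_i|^\eta)\big)|\zeta_i|^{W_i},
\end{equation}
where the last error is strictly upper triangular. These formulas may be differentiated by $\zeta_i\partial_{\zeta_i}$, by its conjugate, and in the parameters. In particular $U\to x_i$, and we can define
\[
\cS=\lim_{\delta\to0}\Big(S_\delta[h]+2\pi\log\delta\sum_i(W_i,W_i)\Big),\qquad \cI=\frac{\cS}{2\pi}+\sum_{i=1}^n(W_i,\varphi_i).
\]
Up to an additive constant, $\cS$ is the function of \cite{MT21}. The entries of $e^{\varphi_i}$ are the squared norms of the columns of $x_i$ in the tautological lines. The next lemma is a form of \cite[Theorem 1]{MT21} which includes the motion of the marked points.

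\begin{lemma}\label{variation}
The function $\cI$ extends to a smooth $G$-invariant function of stable $(g_1,\dots,g_n)$, such that $\cI(g_1b_1,\dots,g_nb_n)=\cI(g_1,\dots,g_n)+\sum_i\log|b_i|^{2W_i}$ for $b_i\in B_-$. It satisfies
\begin{equation}\label{dI}
t^{(i)}\cI=\tr(tA_i),\qquad \frac{\partial\cI}{\partial z_i}=\sum_{j\neq i,n}\frac{\tr(A_iA_j)}{z_i-z_j}.
\end{equation}
\end{lemma}

\begin{proof}
Put $u=e^{-\varphi}(U^{-1}U_{\bar z})^*e^\varphi$, so that $U^{-1}AU=-u+\varphi_z-U^{-1}U_z$. Since $h$ is a critical point, a variation of $x$ changes $S_\delta$ only by the divergence
\[
2\,\mathrm{Re}\iint_{X_\delta}\partial_{\bar z}\Big((\varphi_z,\dot\varphi)+2\tr(uU^{-1}\dot U)\Big)d^2z .
\]
Here $\tr(uU^{-1}\dot U)=-\tr(A\dot UU^{-1})$. Stokes' theorem and \eqref{asymp} give
\[
\dot\cS=-2\pi\sum_i(W_i,\dot\varphi_i)+4\pi\,\mathrm{Re}\sum_{i<n}\tr(A_i\dot x_ix_i^{-1}).
\]
This is the first formula for $t\in\mathfrak n$ and $i<n$. Extend $\cI$ by the stated rule in the $b_i$. The formula then holds for $t\in g_i\mathfrak b_-g_i^{-1}$ as well, because $A_i\in g_i(W_i+\mathfrak n_-)g_i^{-1}$. Since $\sum A_i=0$, the function $\cI$ is $B_-$-invariant on the set $g_n\in B_-$. It therefore has a $G$-invariant extension, which satisfies the first formula for all $t$ and $i$.

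To move $z_i$, pull the fields back by the diffeomorphism $z\mapsto z+\vep v$, where $v$ equals $\dot z_i$ near $z_i$ and vanishes near the other marked points. The variation of the fields contributes nothing to $\dot\cI$, by the above computation with $\dot x=0$. The variation of the complex structure changes $S_\delta$ by
\[
-2\,\mathrm{Re}\iint v_{\bar z}\Big((\varphi_z,\varphi_z)+2\tr(uU^{-1}U_z)\Big)d^2z=-2\,\mathrm{Re}\iint v_{\bar z}\tr A^2\,d^2z .
\]
This equals $2\pi\,\mathrm{Re}\,(\dot z_i\,\mathrm{Res}_{z_i}\tr A^2)$, which gives the second formula.
\end{proof}

\section{The quantum WZNW model}\label{quantum}

\subsection{Random Cholesky decomposition}\label{fields}
Formally, the model of level $\kappa+r$ is the measure $\exp(-\frac{\kappa+r}{2\pi}S[h])Dh$. For fixed $\varphi$ the action is Gaussian in $U^{-1}U_{\bar z}$. The formal evaluation in \cite{GK89,FGK91} turns $\varphi$ into a free field with coupling $\kappa$, and retains only those entries of $U^{-1}U_{\bar z}$ which correspond to simple roots. We take the outcome as a definition. From now on $\varphi$ and $U$ denote random fields, while $h$ remains the Mehta--Seshadri metric.

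Let $\kappa>1$. In the \emph{basic system} the point $z_i$ carries the strictly dominant charge $\lambda_i=-\kappa W_i$. In the \emph{extended system} there is one more marked point $z_0\in X_0$, with charge $\lambda_0=I_r/r-E_{rr}$, and the charge at $z_1$ is changed to $\lambda_1=-\kappa W_1-\lambda_0$. We call $z_0$ \emph{light} and the other marked points \emph{heavy}. The element
\[
s=2\rho+\sum_i\lambda_i
\]
is the same in both systems. Constants denoted by $C$ and $c$ are positive, independent of $\kappa$, and locally uniform in the marked points.

Let $\sd(z,z')=|z-z'|(1+|z|^2)^{-1/2}(1+|z'|^2)^{-1/2}$ be the chordal distance. Let $\varphi$ be the centered $\mathfrak a$-valued Gaussian field on $\CC\PP^1$ with
\[
\EE\,(\lambda,\varphi(z))(\lambda',\varphi(z'))=-\frac2\kappa(\lambda,\lambda')\log\sd(z,z').
\]
For $a=1,\dots,r-1$ define the Gaussian multiplicative chaos \cite{Kah85,RV14}
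\[
M_a(dy)=\prod_i\sd(y,z_i)^{2(\lambda_i,\gamma_a)/\kappa}\,{:}e^{-(\gamma_a,\varphi(y))}{:}\,d^2y .
\]
It is subcritical because $\kappa>1$, and it has no atoms. Given $\varphi$, let $\Xi_a$ be independent complex white noises with $\EE(|\Xi_a(f)|^2\,|\,\varphi)=\int|f|^2dM_a$.

A \emph{kernel} is a function $K(y_1,\dots,y_m)$ in which each variable $y_l$ has a color $a_l$. Its multiple Wiener integral is $\bI(K)=\int K\prod_l\Xi_{a_l}(dy_l)$. No conjugated noises occur, so $\bI(K)\bI(K')=\bI(K\otimes K')$; see \cite{Ito52}. We give $y_l$ the charge $-\gamma_{a_l}$, write $\sq_P$ for the charge of any point $P$, and put
\[
w(y)=\prod\sd(P,P')^{-2(\sq_P,\sq_{P'})/\kappa},
\]
where the product is over the pairs $\{y_l,y_{l'}\}$ and $\{y_l,z_i\}$. By Girsanov's theorem,
\begin{equation}\label{girsanov}
\EE\int V(y)\prod_lM_{a_l}(dy_l)=\int\EE^y[V(y)]\,w(y)\,dy,\qquad\EE|\bI(K)|^2\le m!\int|K|^2w\,dy,
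\end{equation}
where under $\EE^y$ the points $y_l$ are added to the marked points in the definition of the measures $M_a$.

The random field $U(z)\in N$ is defined by $U_{pq}(z)=\bI(k_{pq}(z;\cdot))$ for $p<q$, where
\[
k_{pq}(z;y)=\frac{1}{(z-y_{q-1})(y_{q-1}-y_{q-2})\cdots(y_{p+1}-y_p)}
\]
and $y_a$ has color $a$. Thus $U(\infty)=1$, and at the level of kernels the columns of $U$ satisfy
\begin{equation}\label{columns}
U_{q+1}(z)=\mathbf e_{q+1}+\int\frac{U_q(y)\,\Xi_q(dy)}{z-y}.
\end{equation}
We only evaluate $U$ at marked points, where it exists by Section \ref{power}. A \emph{chain at $z_i$} is one of the kernels $k_{pq}(z_i;\cdot)$, with the restriction $q=r$ if $i=0$.

A \emph{test function} in the basic system is a continuous function $F$ on $G^n$ such that
\begin{equation}\label{homog}
F(g_1b_1,\dots,g_nb_n)=\prod_{i=1}^n|b_i|^{-2\lambda_i}F(g_1,\dots,g_n),\qquad b_i\in B_-,
\end{equation}
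and whose support is a compact subset of $\cY$. In the extended system a test function is $F=\xi^*Q\xi$, where $\xi$ is the last column of a further variable $g_0\in G$, and the entries of the matrix $Q$ are functions of the kind just described.

\begin{definition}
The \emph{correlation function} is the functional
\[
\cZ(F)=\Pi(z)\int_B\EE\,F\big((bU(z_i))_i\big)\,db,
\]
where $db$ is a left Haar measure and
\[
\Pi(z)=\prod_{i<j}\sd(z_i,z_j)^{-2(\lambda_i,\lambda_j)/\kappa}\prod_{i<n}(1+|z_i|^2)^{-2\Delta_i},\qquad\Delta_i=-\frac{(\lambda_i,\lambda_i+2\rho)}{2\kappa}.
\]
\end{definition}

The basic system gives a positive measure. The extended system gives a measure with values in nonnegative Hermitian matrices. It represents the insertion at $z_0$ of the field $Ue^{-\varphi}U^*$, in which only the term $e^{-\varphi_{rr}}U_rU_r^*$ survives renormalization.

Put $\mathbf U=(U(z_i))_{i<n}$. Writing $b=ut$ with $u\in N$ and $t\in T$, we get
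\begin{equation}\label{slice}
\cZ(F)=\Pi\int_N\EE\,\widehat{F_u}(\mathbf U)\,du,\qquad\widehat V(x)=\int_T|t|^{-2s}V(txt^{-1})\,dt,
\end{equation}
where $F_u(x)=F((ux_i)_{i<n},u)$. The factor $\Pi$ is chosen so that
\begin{equation}\label{coulomb}
\Pi\,w=\prod_{\{P,P'\}}|P-P'|^{-2(\sq_P,\sq_{P'})/\kappa}\prod_P(1+|P|^2)^{(\sq_P,\,s-\beta_y)/\kappa},\qquad\beta_y=\sum_l\gamma_{a_l},
\end{equation}
where $P,P'$ run over the $y_l$ and the finite marked points.

\subsection{Power counting}\label{power}
Consider $m\le C\kappa$ variables, and put $\tau_0=c/m$ with $c$ small. For $\tau<\tau_0$, join any two of the points $y_l,z_i$ whose chordal distance is less than $\tau$. The connected components with at least two points are the \emph{clusters} at scale $\tau$. A cluster $S$ is either \emph{anchored} at one marked point, of charge $\lambda_S$, or is \emph{free}, in which case we put $\lambda_S=0$. Let $|S|$ be the number of variables in $S$ and $\beta_S$ the sum of their simple roots, so that $(\rho,\beta_S)=|S|$.

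Put $\|K\|=|K|\prod_l(1+|y_l|^2)$. We say that $K$ has \emph{degrees} $d(S)$ with constant $C_0$ if
\[
\|K(y)\|\le C_0\exp\Big(-\int_0^{\tau_0}\sum_S\big(d(S)-|S|\big)\frac{d\tau}\tau\Big),
\]
where the sum is over the clusters at scale $\tau$. We use three rules.

(a) A chain at $z_i$ is a path from $z_i$ to $\infty$, and $\|k\|$ is comparable with the product of $1/\sd$ over its edges. Hence $d(S)$ is the number of maximal subpaths in $S$ that are not attached to the marked point of $S$. Every maximal subpath contributes a root to $\beta_S$.

(b) Let $K\,dy$ be a rational form in a bounded number of variables, with poles only where two points collide. Then $d(S)-|S|$ may be taken to be the order of vanishing of $\|K\|$ when $S$ is contracted. Indeed, these contractions give the components of the normal crossing boundary of the Fulton--MacPherson compactification \cite{FM94}. The equation of the component of $S$ is comparable with $\exp(-\int d\tau/\tau)$, integrated over the scales at which $S$ is a cluster.

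(c) For a tensor product of kernels of bounded size the degrees add, and the constant is at most $(Cm)^{Cm}$. Indeed, the clusters of one factor are the traces of the total clusters, except when one of its distances lies in $[\tau,Cm\tau]$.

\begin{lemma}\label{counting}
Suppose that $K$ has degrees $d(S)$ with constant $C_0$. Put
\[
e(S)=2d(S)-2f_S+\frac{2(\lambda_S+\rho,\beta_S)-(\beta_S,\beta_S)}{\kappa},
\]
where $f_S=1$ for free and $f_S=0$ for anchored clusters. If $e(S)\geq\epsilon$ for all $S$, where $0<\epsilon\le1$, then $\int|K|^2w\,dy\le C_0^2(Cm/\epsilon)^{Cm}$.
\end{lemma}

\begin{proof}
The distance between two points differs by a factor at most $Cm$ from the minimum of $\tau_0$ and the scale at which they merge. The absolute values of the exponents in $w$ add up to at most $Cm$, and the exponents of the pairs inside $S$ add up to the fraction in $e(S)$.

Identify the marked points and take a minimal spanning tree, with edge lengths $l_1,\dots,l_m$. The edges shorter than $\tau$ span the clusters, and $|S|-f_S$ of them lie in $S$. Therefore
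\[
\|K\|^2w\prod_jl_j^2\le C_0^2(Cm)^{Cm}\exp\Big(-\int_0^{\tau_0}\sum_Se(S)\frac{d\tau}{\tau}\Big)\le C_0^2(Cm)^{Cm}\prod_jl_j^{\epsilon/m},
\]
since there is a cluster at every scale above $\min l_j$. There are at most $(Cm)^m$ trees, and for each of them the spherical volume element is at most $C^m\prod l_j\,dl_j$. Integration gives the claim.
\end{proof}

For a single chain with $j$ maximal subpaths in $S$ we have $(\beta_S,\beta_S)=2j\le2|S|$. It follows that $e(S)>0$ for all $S$. Hence the entries of $U$ that we use are square integrable for every $\kappa>1$, and for large $\kappa$ their second moments are at most $\kappa^C$.

\subsection{Conformal blocks and stability}\label{blocks}
Let $v_i$ be vectors in finite-dimensional representations of $G$, and let $\Psi$ be a linear form on their tensor product. Put $e_a=E_{a,a+1}$. Expanding $U$, we obtain the finite sum
\[
\Psi\Big(\bigotimes_iU(z_i)v_i\Big)=\sum_m\frac1{m!}\sum_{a_1,\dots,a_m}\bI\big(\omega(e_{a_1},\dots,e_{a_m};v)\big).
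\]
Here, for $u_l\in\mathfrak n$, the kernel $\omega(u_1,\dots,u_m;v)$ is the weight function of \cite{SV91}. It is the sum over all distributions of the variables into ordered lists, one for each finite $z_i$, where the list $(l_1,\dots,l_j)$ acts on $v_i$ by $u_{l_1}\cdots u_{l_j}/((z_i-y_{l_j})\cdots(y_{l_2}-y_{l_1}))$. Its partial fraction expansion in $y_1$ is
\begin{equation}\label{recursion}
\omega(u_1,\dots,u_m;v)=\sum_{z_i\neq\infty}\frac{\omega(u_2,\dots,u_m;u_1^{(i)}v)}{z_i-y_1}+\sum_{l>1}\frac{\omega(u_2,\dots,[u_1,u_l],\dots,u_m;v)}{y_l-y_1}.
\end{equation}
Iterated residues at the $z_i$ recover all derivatives of $\Psi(\bigotimes x_iv_i)$ at $x=1$. Thus a nonzero polynomial on $N^{n-1}$ has a nonzero kernel.

A \emph{conformal block} of type $((\lambda_i')_i;\ell)$ is a linear form on a tensor product of integrable $\widehat{\mathfrak{sl}}_r$-modules of level $\ell$ which is invariant under the currents regular outside the marked points. Our convention is that the energy zero part of the $i$-th module has a lowest vector $v_i$ of weight $-\lambda_i'$. We regard a block as the $G$-invariant function $\Psi(\bigotimes g_iv_i)$, and use the following known facts.
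\begin{enumerate}
\item[(B1)] Blocks of a given type form an algebraic vector bundle over the space of marked points. Their correlation functions with the currents $u_l(y_l)$ obey \eqref{recursion}, and so equal $\omega$ up to sign. When a cluster $S$ is contracted at rate $t$, the coefficient of $t^{d-|S|}$ is the value of the block on a vector of energy $d$ and weight $\beta_S-\lambda_S'$. This vector lies in the module at the marked point of $S$, or in the vacuum module if $S$ is free \cite{TUY89}.
\item[(B2)] If a weight $\beta-\lambda'$ occurs with energy $d$ in such a module, or in a tensor product of such modules with total type $(\lambda';\ell)$, then
\begin{equation}\label{kac}
(\beta,\beta)\le2(\lambda',\beta)+2\ell d .
\end{equation}
This is the inequality $|\mu|^2\le|\Lambda|^2$ of \cite[Proposition 11.4]{Kac90}. Its proof uses only that the weights are invariant under the affine Weyl group and lie below the dominant weight $\Lambda$.
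\item[(B3)] If the weights $-\lambda_i'/\ell$ at each point differ by less than $1$, and given flags are stable for these weights, then some block whose type is a positive multiple of $((\lambda_i')_i;\ell)$ does not vanish at these flags. Indeed, the blocks are the sections of the ample theta bundle on the moduli space \cite{Pau96,LS97,Tel00}.
\end{enumerate}

For a compact set $\cK\subset Y$ and $s'\in\mathfrak a$ define the random variable
\[
J_{s'}=\sup\big\{|t|^{-2s'}:\ t\in T,\ (tU(z_i)t^{-1})_{1\le i<n}\in\cK\big\},
\]
with $\sup\emptyset=0$. Since $T$ acts properly, $|\widehat V(\mathbf U)|\le CJ_s\sup|V|$ for any function $V$ on $Y$ supported in $\cK$.

\begin{proposition}\label{upper}
For every $L>0$ there is a $\kappa_0$, independent of $\cK$ and of the marked points, with the following property. Let $R=1$, or let $R=\bI(k)$ where $|k|$ is bounded by the modulus of a tensor product of at most two chains, at most one of them light. If $\kappa\geq\kappa_0$ and $|s'-s|\le L$, then
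\[
\EE\,|R|^2J_{s'}\le e^{C\kappa\log\kappa}.
\]
For $R=1$ the bound is uniform over all $z_0\in X_0$.
\end{proposition}

\begin{proof}
\emph{Step 1: choice of blocks.} Add an auxiliary marked point $z_*$, which varies in a small disk $D$ away from the heavy points and carries an arbitrary flag $x_*$. Stability is an open condition on the weights, uniformly in the flags and the marked points. Hence there are $\epsilon_0>0$ and a neighborhood of $(-W_1,\dots,-W_n,0;1-2\epsilon_0)$, among the types with $\lambda'_*$ dominant, in which every $(x,x_*)\in Y\times G/B_-$ is stable. Choose finitely many rational types whose convex hull is a smaller such neighborhood.

By (B1) and (B3), the variety of all $(z,z_*,x,x_*)$ is covered by finitely many Zariski open sets, on each of which there are nowhere vanishing blocks $\Psi_j$ whose types are multiples of the chosen ones. The monomials in the $\Psi_j$ realize every vector in the cone of these types up to a bounded error. Take monomials $\Psi_\sigma$ whose types approximate
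\[
\big((-\kappa W_i-L_1\rho)_{1\le i\le n},\ (nL_1+2)\rho+\sigma;\ (1-2\epsilon_0)\kappa\big),
\]
where $\sigma$ runs over the vertices of a simplex around $0$ in $\mathfrak a$. Let $s_\sigma$ be the sum of all the weights $\lambda'$ of $\Psi_\sigma$, so that $s_\sigma-s-\sigma$ is bounded. We choose successively the simplex, the number $L_1$, a strictly dominant charge $\lambda_*$, and $\kappa_0$ large enough to ensure the following:
\begin{itemize}
\item the convex hull of the $s_\sigma$ contains $(1+1/\kappa)s'$ whenever $|s'-s|\le L$;
\item $\lambda_i-\lambda_i'-4\rho$ is dominant for $i=1,\dots,n$ and for $i=*$;
\item $\ell+2r\le(1-\epsilon_0)\kappa$.
\end{itemize}
The charge $\lambda_*$ does not depend on $\kappa$. Let $\EE^*$ denote expectation with this charge inserted at $z_*$.

Conjugation by $t\in T$ multiplies $|\Psi_\sigma(x,x_*)|$ by $|t|^{s_\sigma}$. Cover the compact set of $(z,z_*,x,x_*)$ with $x\in\cK$ by finitely many compact subsets of our Zariski open sets. On each of them, for $x_*\in N$, we have $|\Psi_\sigma|\geq e^{-C\kappa}\|x_*v_*\|\geq e^{-C\kappa}$, where $v_*$ is a unit vector. Consequently
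\begin{equation}\label{majorant}
J_{(1+1/\kappa)s'}\le e^{C\kappa}\sum_\Psi|\Psi(\mathbf U,U(z_*))|^2,
\end{equation}
where the sum is over a bounded number of the monomials $\Psi_\sigma$.

\emph{Step 2: second moments.} We have $R\,\Psi(\mathbf U,U(z_*))=\bI(K)$, where $K$ is the tensor product of $k$ and the kernels of the factors of $\Psi$. It has $O(\kappa)$ variables. For a cluster $S$ write $\beta=\beta_S=\beta'+\beta''$ and $d(S)=d'+d''$, for the parts coming from $\Psi$ and from $k$. By (B1), (B2) and the rules (b), (c), the pair $(\beta',d')$ satisfies \eqref{kac}.

Suppose that $S$ is anchored at a heavy point or at $z_*$. Since $(\gamma_a,\beta'')\le4$, we have $(\beta,\beta)\le(\beta',\beta')+8|S|$. Therefore
\[
\kappa e(S)\geq2(\kappa-\ell)d'+2(\lambda_S-\lambda_S'+\rho,\beta)-8|S|\geq2 .
\]

Suppose that $S$ is free or anchored at $z_0$. Let $j$ be the sum of $d'$ and the number of all maximal subpaths of $k$ in $S$. Then $\beta$ is a sum of at most $j$ roots, and $d(S)-f_S\geq j-1$. By \eqref{kac} and the Cauchy--Schwarz inequality, $(\beta,\beta)\le2(\ell+2r)j$. Hence
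\[
e(S)\geq2(j-1)-\frac2\kappa\min\big(j^2,(1-\epsilon_0)\kappa j\big),
\]
which is at least $1$ for all $j\geq2$ when $\kappa$ is large. If $j=1$, then $\beta$ is a root and $\kappa e(S)=2\kappa(d(S)-f_S)+2(|S|-1)+2(\lambda_S,\beta)$. One of these three nonnegative terms is at least $2$.

Thus $e(S)\geq2/\kappa$ in all cases. Lemma \ref{counting} and \eqref{girsanov} give $\EE^*|R\Psi|^2\le e^{C\kappa\log\kappa}$. If $R=1$, the point $z_0$ enters $w$ only through factors which are at most $1$, and it can be ignored.

\emph{Step 3: removal of $z_*$.} Let $M_*=\int_D{:}e^{(\lambda_*,\varphi)}{:}\,d^2z_*$. Girsanov's theorem and \eqref{majorant} give $\EE\,M_*|R|^2J_{s'}^{1+1/\kappa}\le e^{C\kappa\log\kappa}$. By H\"older's inequality,
\[
\EE|R|^2J_{s'}\le\Big(\EE\,M_*|R|^2J_{s'}^{1+1/\kappa}\Big)^{\frac\kappa{\kappa+1}}\Big(\EE\,|R|^2M_*^{-\kappa}\Big)^{\frac1{\kappa+1}}.
\]
For a fixed subcritical parameter, the probability that the chaos mass of a disk is less than $e^{-t}$ is at most $Ce^{-ct^2}$ \cite[Lemma 4.5]{DS11}. Together with Kahane's convexity inequality \cite{Kah85}, this gives $\EE M_*^{-\kappa}\le e^{C\kappa^2}$. The same bound holds under $\EE^y$, uniformly in the at most $2r$ variables $y$ of $k$, because one of finitely many fixed subdisks of $D$ stays away from all of them. Finally $\int|k|^2w\le\kappa^C$, by Step 2 with $\Psi=1$. So the last factor is at most $e^{C\kappa}$.
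\end{proof}

We also need a rough estimate in the other direction.

\begin{lemma}\label{lower}
In the basic system, locally in the marked points, there is a compact set $\cK_0\subset Y$ such that $\PP(\mathbf U\in\cK_0)\geq e^{-C\kappa\log^2\kappa}$ for all large $\kappa$.
\end{lemma}

\begin{proof}
Choose closed disks $D_a\subset X_0$ with disjoint compact neighborhoods $D_a'\subset X_0$. Choose smooth functions $\psi_a\geq0$ which vanish exactly on $D_a$ and equal a large constant $L$ outside $D_a'$. Shift $\varphi$ by the smooth function which multiplies each $M_a$ by $\kappa^{-2\psi_a}$. By the Cameron--Martin formula, the density of the shifted law has second moment at most $e^{C\kappa\log^2\kappa}$.

Under the shifted law $U_{pq}(z_i)$ becomes $\bI(k_{pq}\prod_a\kappa^{-\psi_a(y_a)})$. The region where some $y_a\notin D_a'$ contributes at most $\kappa^{C-2L}$ to the second moment, which tends to $0$. On $\prod D_a'$ the kernels are smooth, and each $M_a$ converges in probability to a smooth positive measure. Hence $\mathbf U$ converges in law to the same multiple integrals, formed with ordinary white noises on the disks $D_a$.

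Take a nonzero $T$-homogeneous polynomial which vanishes on $N^{n-1}\setminus Y$. Its kernel is a nonzero rational function, so it does not vanish identically on a product of these disks. Thus the limit lies with positive probability in the interior of some compact set $\cK_0\subset Y$. The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\section{Ward identities}\label{ward}

\subsection{An algebraic identity}
Let $x_c$ denote the matrix entry of $x_i\in N$ that corresponds to a chain $c$ at $z_i$. Let $k_c$ be its kernel, $\beta_c$ the sum of its simple roots, and $\partial_c=\partial/\partial x_c$. The points of $c$ are its variables and $z_i$. We also allow the \emph{empty chain} at $z_i$, for which $k_c=1$, $\partial_c$ is the identity, and the only point is $z_i$. Through \eqref{homog}, the operators $t^{(i)}$ act on functions of $x_i\in N$ as first order holomorphic differential operators.

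The next lemma is a form of the basic identity of \cite{SV91}. It is an equality between the coefficients of $\partial_c\partial_{c'}$. These are regarded as formal multiple integrals, that is, as rational kernels up to permutations of variables of equal color.

\begin{lemma}\label{algebra}
For distinct finite marked points $z_i$ and $z_j$, we have at $x=\mathbf U$
\begin{align}
\sum_{c\text{ at }z_i}\ \sum_{c'\text{ at }z_j}\bI\Big(k_ck_{c'}\sum_{P\in c,\,P'\in c'}\frac{(\sq_P,\sq_{P'})}{P-P'}\Big)\partial_c\partial_{c'}&=\frac{\Omega_{ij}}{z_i-z_j},\label{alg1}\\
\sum_{c'\text{ at }z_j}\bI\Big(k_{c'}\sum_{P'\in c'}\frac{(-\gamma_a,\sq_{P'})}{y-P'}\Big)\partial_{c'}&=E_{a+1,a}^{(j)}.\label{alg2}
\end{align}
Here empty chains are included, and $y$ is an additional variable of color $a$.
\end{lemma}

\begin{proof}
Write $z=z_i$ and $z'=z_j$, and work with $\mathrm{GL}(r,\CC)$. A function on $N$ together with a charge $\lambda$ is the same as a local function on $B\subset G/N_-$ of holomorphic weight $-\lambda$. In these terms both sides of \eqref{alg1} are derivations in each argument. It is therefore enough to compare them on the coordinates of $B$, which are the columns $U_q$ with charge $-E_{qq}$. Denote the left side by $\{\cdot\,,\cdot\}$.

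An element $t$ sends $U_q(z)$ to $\pi_q(z)\,t\,U_q(z)$, where $\pi_q(z)$ is the projection onto the span of $\mathbf e_1,\dots,\mathbf e_q$ along the remaining columns of $U(z)$. Both sides are antisymmetric under the exchange of the two points. So we have to show that for $q\geq q'$
\begin{equation}\label{bracket}
\{U_q(z),U_{q'}(z')\}=\frac{U_{q'}(z')\otimes\pi_{q'}(z')U_q(z)}{z-z'}.
\end{equation}

In \eqref{columns}, the passage from $U_q(y)$ to $U_{q+1}(z)$ adds the charges $-E_{q+1,q+1}$ at $z$ and $E_{q+1,q+1}$ at $y$. These are orthogonal to all the earlier charges. For $q=q'$ the projection acts trivially, and we use induction on $q$, the case $q=1$ being clear. The terms of $\{U_{q+1}(z),U_{q+1}(z')\}$ with one integral agree with \eqref{bracket} because $\frac1{z'-y'}\big(\frac1{z-z'}-\frac1{z-y'}\big)=\frac1{(z-z')(z-y')}$. In the term with two integrals, the new charges give $U_q(y)\otimes U_q(y')$ the coefficient
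\begin{multline*}
\frac1{(z-y)(z'-y')}\Big(\frac1{z-z'}-\frac1{z-y'}-\frac1{y-z'}+\frac1{y-y'}\Big)\\
=\frac1{(z-y')(z'-y)}\Big(\frac1{z-z'}+\frac1{y-y'}\Big).
\end{multline*}
After the exchange $y\leftrightarrow y'$, the contribution of $\{U_q(y),U_q(y')\}$ cancels the term with $1/(y-y')$. What remains is \eqref{bracket}.

To pass from $(q,q')$ to $(q+1,q')$, note that the new charges do not interact with $U_{q'}$, and that
\[
\int\frac{\pi_{q'}(z')U_q(y)\,\Xi_q(dy)}{(z-y)(y-z')}=\frac{\pi_{q'}(z')\big(U_{q+1}(z)-U_{q+1}(z')\big)}{z-z'}=\frac{\pi_{q'}(z')U_{q+1}(z)}{z-z'}.
\]
This proves \eqref{alg1}. Formula \eqref{alg2} is the coefficient of $1/z$ at $z=\infty$ in \eqref{alg1}, applied to $U_{a,a+1}(z)$ with charge $0$.
\end{proof}

\subsection{Integration by parts}
The individual kernels on the left of \eqref{alg1} are not square integrable. We control them by the weight $\Theta=\prod\sd(y_l,y_{l'})^\delta$, where the product is over the pairs of variables of equal color.

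\begin{lemma}\label{theta}
For kernels in a bounded number of variables, a sufficiently small $\delta>0$, and large $\kappa$, the following hold.
\begin{enumerate}
\item If $K$ is a tensor product of chains, at most one of them light, then $\int\Theta^{-1}|K|^2w<\infty$.
\item Let $K$ be a tensor product of possibly empty chains at distinct marked points, multiplied by $(P-P')^{-1}$ with $(\sq_P,\sq_{P'})\neq0$. Suppose that $P'$ belongs to one of the chains, and that $P$ belongs to another one or is an additional variable. Then $\int\Theta|K|^2w<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
We apply Lemma \ref{counting}. The factor $\Theta^{\pm1}$ changes $e(S)$ only if a color repeats in $S$. In that case $\Theta$ raises it by at least $\delta$, and $\Theta^{-1}$ lowers it by at most $C\delta$. The denominators of $K$ form a forest, so $d(S)\geq f_S$. This also holds at $\infty$, because $|P-P'|^{-1}=\sd(P,\infty)\sd(P',\infty)/\sd(P,P')$.

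At a heavy point $(\lambda_S,\beta_S)/\kappa\geq c$, which suffices when $\delta$ is small. Any other cluster with $d(S)>f_S$ has $e(S)\geq2-C\delta-C/\kappa$. There remain the free and light clusters which are connected in the forest. If a color repeats in such a cluster, we are in case (2), and $e(S)\geq\delta-C/\kappa$. If no color repeats, then $(\beta_S,\beta_S)\le2|S|$. Moreover $\beta_S$ is then a root in the free case, and $(\lambda_0,\beta_S)=1$ in the light case. Either way $e(S)\geq2/\kappa$.
\end{proof}

\begin{proposition}\label{wardprop}
Let $\kappa$ be large. Let $V$ be a smooth compactly supported function on $Y$ in the basic system, or $V=\xi^*Q\xi$ with such entries of $Q$ in the extended system. Put $f_a=\sum_{j<n}E_{a+1,a}^{(j)}$. Then $\EE\,\widehat{f_aV}(\mathbf U)=0$, and
\[
\kappa\frac{\partial}{\partial z_i}\Big(\Pi\,\EE\,\widehat V(\mathbf U)\Big)=-\sum_{j\neq i,n}\frac{\Pi\,\EE\,\widehat{\Omega_{ij}V}(\mathbf U)}{z_i-z_j}
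\]
for $1\le i<n$ in the basic system, and for $i=0$ in the extended system.
\end{proposition}

\begin{proof}
In Steps 1--3 we do not integrate over $T$, and $V$ may have any compact support in $N^{n-1}$.

\emph{Step 1: a regularized identity.} Let $\chi$ be a smooth function on $\CC$ which equals $1$ on $|u|\le1$ and vanishes on $|u|\geq2$. In all chains replace each factor $1/u$ by $(\chi(\vep u)-\chi(u/\vep))/u$. The kernels $k_c$ become smooth and compactly supported, and they remain invariant under a simultaneous translation of all points of $c$.

Let $D_P$ and $\bar D_P$ be the derivatives with respect to $\Xi$ and $\bar\Xi$ at a colored point $P$, and put $\bar D_y=\prod_l\bar D_{y_l}$. Define
\[
\Gamma_V(y)=\Pi\,w(y)\,\EE^y\big[\bar D_yV(\mathbf U)\big].
\]
Gaussian integration by parts in $\Xi$ and \eqref{girsanov} give
\begin{equation}\label{ibp}
\Pi\,\EE[\bI(K)V(\mathbf U)]=\int K\,\Gamma_V\,dy,\qquad\Gamma_{x_cV}(y)=\int k_c(y')\,\Gamma_V(y,y')\,dy'.
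\end{equation}

Each term of $\bar D_yV$ is a derivative of $V$ times a product of conjugated chain integrals, in which some variables are frozen at points of $y$. Let $P,P'$ be among the $y_l$ and the finite marked points. To form $(\bar D_yV)^{PP'}$, keep the terms in which $P$ and $P'$ are joined by an edge of a conjugated chain, and apply $\partial/\partial P$ to the factor of this edge. Put
\[
\Gamma_V^{PP'}=-\frac{(\sq_P,\sq_{P'})}{P-P'}\,\Gamma_V+\kappa\,\Pi\,w\,\EE^y\big[(\bar D_yV)^{PP'}\big].
\]
This expression is antisymmetric in $P$ and $P'$, and it obeys the second formula in \eqref{ibp}. Let $\cE=\sum_c\beta_cx_c\partial_c$ be the Euler operator, with values in $\mathfrak a$.

Suppose that $y$ has distinct colors and $P\in y$, or that $y$ is empty and $P$ is a finite marked point. We claim that, in the sense of distributions,
\begin{multline}\label{hierarchy}
\kappa\,\partial_P\Gamma_V(y)=\sum_{P'\neq P}\Gamma_V^{PP'}(y)+\sum_c\int k_c(y')\sum_{P'\in y'}\Gamma^{PP'}_{\partial_cV}(y,y')\,dy'\\
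+\kappa\sum_c\int\partial_Pk_c(y')\,\Gamma_{\partial_cV}(y,y')\,dy'+\frac{\bar P}{1+|P|^2}\,\Gamma_{(\sq_P,\,s-\beta_y-\cE)V}(y),
\end{multline}
where $c$ runs over the nonempty chains. Indeed, $P$ enters $\Gamma_V$ in four ways.

First, it enters $\Pi w$. By \eqref{coulomb} this gives the first part of each $\Gamma^{PP'}_V$, and the part of the last term that contains $s-\beta_y$.

Second, it enters the measures $M_a$ under $\EE^y$. Applied to the logarithm of the density at $P'$, the operator $\kappa\partial_P$ gives
\begin{equation}\label{force}
-(\sq_P,\sq_{P'})\Big(\frac1{P-P'}-\frac{\bar P}{1+|P|^2}\Big).
\end{equation}
A variation $\dot M$ of the covariance of $\Xi$ acts on expectations as $\int\dot M(dP')D_{P'}\bar D_{P'}$, and $D_{P'}V=\sum_c\partial_cV\cdot D_{P'}\bI(k_c)$. We integrate by parts the noises which remain in $D_{P'}\bI(k_c)$. This gives the first part of each $\Gamma_{\partial_cV}^{PP'}$ and, by \eqref{ibp}, the term with $\cE$.

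Third, $P$ enters the edges of conjugated chains. If the other end $P'$ of the edge is frozen or marked, we get the second part of $\Gamma_V^{PP'}$. Otherwise $P'$ is integrated against $\bar\Xi(dP')$, which we replace by $M(dP')D_{P'}$. Treating $D_{P'}$ as before, we get the second part of $\Gamma_{\partial_cV}^{PP'}$.

Fourth, a marked point enters its own unconjugated chains, and this gives the third sum.

These computations are immediate if $\varphi$ is first mollified. The mollified covariances are bounded above by $C-\frac2\kappa\log\sd$, and their gradients are $O(1/\sd)$. For large $\kappa$, the product of $w(y,y')$ and the mollified \eqref{force} thus has a locally integrable majorant. The expectations converge boundedly, because the kernels are smooth and compactly supported and only moments of bounded order of local chaos masses occur. So the mollification can be removed, and \eqref{hierarchy} follows.

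\emph{Step 2: cancellation.} Apply \eqref{hierarchy} with $y$ empty and $P=z_i$. For a chain at $z_i$ we have $\partial_{z_i}k_c=-\sum_l\partial_{y_l}k_c$. Integrate by parts in the third sum, and apply \eqref{hierarchy} again to each $y_l$. All terms in which $P$ and $P'$ both belong to chains at $z_i$ cancel by antisymmetry. With empty chains included, we are left with
\begin{equation}\label{regKZ}
\kappa\,\partial_{z_i}\Gamma_V=\sum_{j\neq i,n}\ \sum_{c\text{ at }z_i}\ \sum_{c'\text{ at }z_j}\int k_ck_{c'}\sum_{P\in c,\,P'\in c'}\Gamma^{PP'}_{\partial_c\partial_{c'}V}\ +\ \mathrm{Rem}(V),
\end{equation}
where
\[
\mathrm{Rem}(V)=\Pi\sum_{c\text{ at }z_i}\ \sum_{P\in c}\EE\Big[\bI\Big(\frac{k_c\bar P}{1+|P|^2}\Big)\,\partial_c(\sq_P,s-\cE)V\Big].
\]

\emph{Step 3: the limit $\vep\to0$.} In the extended system $V$ is linear in $\xi$. We use \eqref{ibp} to move any undifferentiated factor $\xi_p$ into the kernel, so that only $\bar\xi$ remains under $\Gamma$. By Lemma \ref{theta}(1) and dominated convergence, the functions $\bar D_y\partial_c\partial_{c'}V$ then converge in $L^2$ of the measure $\Theta^{-1}\prod M(dy_l)\,d\PP$.

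The derivative of a regularized conjugated edge is $O(|P-P'|^{-2})$, and it vanishes for $2\vep<|P-P'|<1/\vep$. Hence $(P-P')(\bar D_y\partial_c\partial_{c'}V)^{PP'}$ tends to $0$ in the same space. By Lemma \ref{theta}(2), the kernels $k_ck_{c'}/(P-P')$ converge in the dual space, which has the weight $\Theta$.

So \eqref{regKZ} holds for $\vep=0$, with the second part of $\Gamma^{PP'}$ omitted, and its integrals converge absolutely. Since $\Gamma$ is symmetric in variables of equal color, Lemma \ref{algebra} and \eqref{ibp} give
\begin{equation}\label{KZrem}
\kappa\,\partial_{z_i}(\Pi\,\EE V)=-\sum_{j\neq i,n}\frac{\Pi\,\EE\,\Omega_{ij}V}{z_i-z_j}+\mathrm{Rem}(V).
\end{equation}

Next take a single point $y=P$ of color $a$, and integrate \eqref{hierarchy} against $\chi(\vep y)$. The derivative of this cutoff is bounded by $C/|z_1-y|$ and tends to $0$ pointwise, so the left side disappears in the limit. The same argument, with \eqref{alg2} in place of \eqref{alg1}, gives
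\begin{equation}\label{Wardrem}
\EE\,f_aV=-\EE\Big[\bI\Big(\frac{\bar y}{1+|y|^2}\Big)(\gamma_a,s-\gamma_a-\cE)V\Big].
\end{equation}

\emph{Step 4: integration over $T$.} Let $V$ be as in the statement. Define $V_j$ by inserting a smooth compactly supported cutoff $\chi'(j^{-1}\log|t|)$ in the integral for $\widehat V$, where $\chi'=1$ near $0\in\mathfrak a$. We have $(s-\cE)\widehat V=0$, and $(s-\cE)V_j$ is $1/j$ times an integral of the same form.

Every term of \eqref{KZrem} for $V_j$ is dominated by a sum of random variables $|R|^2J_{s'}$ as in Proposition \ref{upper}, with $|s'-s|$ bounded in terms of $r$. Hence $\mathrm{Rem}(V_j)=O(1/j)$, and the other terms converge. As $\Omega_{ij}$ commutes with $T$, we obtain the asserted equation in the sense of distributions.

The regularized chain integrals converge in $L^2$ locally uniformly in the marked points. The limit $j\to\infty$ is locally uniform as well, because $s'$ may be varied. So both sides of the equation are continuous, and together with its conjugate it holds classically.

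Finally, $\widehat{f_aV}=f_aV'$, where $V'$ is the analogous integral over $T$ with $(s-\gamma_a-\cE)V'=0$. The same truncation in \eqref{Wardrem} gives $\EE\,\widehat{f_aV}=0$.
\end{proof}

\section{Main results}\label{main}

\subsection{The correlation functions}
The first theorem is the counterpart for vector bundles of the results of \cite{DKRV16,KRV19}.

\begin{theorem}\label{main1}
There is a $\kappa_0$, depending only on the parabolic weights, such that the following hold for every real $\kappa\geq\kappa_0$.
\begin{enumerate}
\item The correlation function $\cZ$ is finite on all test functions, nonzero, positive and $G$-invariant.
\item For every smooth test function $F$ and $1\le i<n$,
\begin{equation}\label{KZ}
\kappa\,\frac{\partial\cZ(F)}{\partial z_i}+\sum_{j\neq i,n}\frac{\cZ(\Omega_{ij}F)}{z_i-z_j}=0 .
\end{equation}
\item If a M\"obius transformation $f$ sends any one of the marked points to $\infty$, then $\cZ_{f(z)}=\prod_i|f'(z_i)|^{-2\Delta_i}\cZ_z$, where the derivatives are taken in the coordinates $\zeta_i$.
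\end{enumerate}
In the extended system, $\cZ$ is likewise finite and $G$-invariant, and \eqref{KZ} holds for $i=0$.
\end{theorem}

\begin{proof}
By \eqref{slice}, Proposition \ref{upper} and Lemma \ref{lower}, the measure $\cZ$ is locally finite and nonzero on $\cY\cap N^n$. By construction it gives no mass to the complement of $N^n$.

The measure $V\mapsto\EE\widehat V(\mathbf U)$ on $Y$ transforms by a character of $T$. By Proposition \ref{wardprop} it is annihilated by the $f_a$ and their conjugates, and hence by $\mathfrak n_-$. The fibers of $Y\to\cN_0$ are connected open subsets of $B_-$-orbits. So, locally over $\cN_0$, this measure is the product of a relatively invariant measure on $B_-$ and a measure on the base.

On the other hand, a $G$-invariant functional on test functions is locally the product of Haar measure and an arbitrary measure on $\cN_0$. Being $B$-invariant, it has the form \eqref{slice} for a measure on $Y$ with the same transformation law under $B_-$. It also gives no mass to the complement of $N^n$. Therefore $\cZ$ is one of these functionals, which proves (1). The same argument applies to the matrix-valued measure of the extended system. By invariance it is enough to check \eqref{KZ} for $F$ supported in $N^n$, where it is Proposition \ref{wardprop}.

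For affine maps, (3) follows from \eqref{KZ}, because $\sum_{i<j<n}\Omega_{ij}$ acts on invariant functionals as the scalar $\kappa(\sum_{i<n}\Delta_i-\Delta_n)$. It remains to treat a rotation $f$ with $f(z_j)=\infty$. The law of $\varphi$ is rotation invariant, so the noises for the rotated points can be realized as the images of $f'(y)\Xi_a(dy)$. Since
\[
\frac{f'(y)}{f(z)-f(y)}=\frac1{z-y}-\frac1{z_j-y},
\]
formula \eqref{columns} shows that the new field at $f(z)$ is $U(z_j)^{-1}U(z)$. The constant factor is absorbed by the integral over $B$, and $\Pi$ is multiplied by $\prod_i|f'(z_i)|^{-2\Delta_i}$.
\end{proof}

In both systems $\cZ$ therefore descends to the moduli space. We write
\[
\cZ(F)=\Big\la\int_GF(g\,\cdot)\,dg\Big\ra .
\]
This defines $\la F\ra$ for $G$-invariant $F$ which satisfy \eqref{homog} and have compact support in $\cN_0$. The operators $\Omega_{ij}$ commute with $G$, so $\la\,\cdot\,\ra$ also satisfies \eqref{KZ}.

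\subsection{The classical limit}
By Lemma \ref{variation}, the function $e^{\kappa\cI}$ satisfies \eqref{homog} in the basic system. Hence
\[
\mu_\kappa(\chi)=\la e^{\kappa\cI}\chi\ra
\]
is an ordinary positive measure on $\cN_0$. In the extended system the same role is played by $e^{\kappa\cI}\phi$, where $\phi=|(C_1^{-1}g_1)_{rr}|^{-2}$.

An \emph{endomorphism} will mean a matrix function $\sigma$ of $z_0\in X_0$ and of stable flags which is equivariant under conjugation by $G$. For $\sigma$ with compact support in $\cN_0$, put
\[
\sH_\kappa(\sigma)=\la e^{\kappa\cI}\phi\;\xi^*h(z_0)\sigma\,\xi\ra .
\]
This is a function of $z_0$. It is the correlation function with the insertion of $\tr(h\sigma h_{\mathrm{qu}}^{-1})$, where $h_{\mathrm{qu}}^{-1}$ is the quantum field. So the second assertion below says that the mean of $h_{\mathrm{qu}}^{-1}$ tends to $h^{-1}$.

\begin{theorem}\label{main2}
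There are constants $C_\kappa>0$, independent of the marked points, and a smooth positive density $\mu$ on $\cN_0$, depending smoothly on the marked points, such that
\[
\lim_{\kappa\to\infty}C_\kappa^{-1}\la e^{\kappa\cI}\chi\ra=\int_{\cN_0}\chi\,d\mu
\]
for every $\chi\in C_c(\cN_0)$. Moreover,
\[
\lim_{\kappa\to\infty}C_\kappa^{-1}\iint_{X_0}\sH_\kappa(\sigma)\,d^2z_0=\iint_{X_0}\int_{\cN_0}\tr\sigma\;d\mu\,d^2z_0
\]
for every continuous endomorphism $\sigma$ with compact support in $X_0\times\cN_0$. Both limits are locally uniform in the marked points.
\end{theorem}

\begin{proof}
\emph{Step 1: the equation for the light point.} Let $\partial=\partial/\partial z_0$, and allow $Q$ to depend on $z_0$. Equation \eqref{KZ} for $i=0$ reads
\[
\partial\la\xi^*Q\xi\ra=\la\xi^*(\cD Q)\xi\ra,\qquad\cD Q=\partial Q-\frac1\kappa\sum_{j=1}^{n-1}\sum_c\frac{(t_c^{(j)}Q)\,t^c}{z_0-z_j}.
\]
Take $Q=e^{\kappa\cI}\phi\,\chi h\sigma$ with $\chi\in C_c^\infty(\cN_0)$, and put $\nabla\sigma=\partial\sigma+[A,\sigma]$. By the first formula in \eqref{dI},
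\begin{equation}\label{basic}
\partial\,\sH_\kappa(\chi\sigma)=\sH_\kappa\Big(\chi\nabla\sigma-\frac1\kappa\,\sigma\Phi_\chi+\frac1\kappa\,\chi\,\cR\sigma\Big),
\end{equation}
where
\[
\Phi_\chi=\sum_{j,c}\frac{(t_c^{(j)}\chi)\,t^c}{z_0-z_j},\qquad\cR\sigma=-(\phi h)^{-1}\sum_{j,c}\frac{t_c^{(j)}(\phi h\sigma)\,t^c}{z_0-z_j}.
\]
The form $\Phi_\chi dz_0$ is the parabolic Higgs field of the covector $\partial\chi$. It is holomorphic on $X_0$, its residues lie in $g_j\mathfrak n_-g_j^{-1}$ for all $j\le n$, and it vanishes only if this covector does. Its adjoint with respect to $h$, denoted by $\Phi_\chi^\dagger$, satisfies $\nabla\Phi_\chi^\dagger=0$.

\emph{Step 2: behavior at the punctures.} Let $\zeta=\zeta_i(z_0)$ be small, and put $Q'=g_i^*Qg_i$. Let $R_{pq}$ be the holomorphic derivative along $g_ie^{\vep E_{pq}}$. Use \eqref{homog}, and take the bases $t_c,t^c$ to be the standard ones conjugated by $g_i$. In the coordinate $\zeta$ we find
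\begin{equation}\label{local}
(\cD Q)'=\partial_\zeta Q'-\frac1{\kappa\zeta}\Big(Q'\Lambda_i+\sum_{p<q}(R_{pq}Q')E_{qp}\Big)+\frac1\kappa\sum(vQ')E .
\end{equation}
The last sum is finite, with first order operators $v$ on $G^n$ and matrices $E$ which stay bounded as $\zeta\to0$. For $i<n$ we have $\Lambda_i=-\lambda_i-\diag(r-1,\dots,1,0)$. For $i=n$ we use that $\sum_{0\le j\le n}\Omega_{0j}=0$ on invariant functions, and this adds the scalar $\Omega_{00}=r-1/r$. In all cases $\Lambda_i/\kappa=W_i+O(1/\kappa)$.

Conjugation by $|\zeta|^{W_i}$, or by $|\zeta|^{\Lambda_i/\kappa}$ for large $\kappa$, makes a strictly lower triangular matrix $O(|\zeta|^\eta)$ and an arbitrary matrix $O(|\zeta|^{\eta-1})$. Say that $\sigma$ has \emph{order} $b$ if, at every puncture, the matrix $|\zeta|^{W_i}g_i^{-1}\sigma g_i|\zeta|^{-W_i}$ and its derivatives along $G^n$ are $O(|\zeta|^b)$. Differential forms are expressed in the coordinate $\zeta$ for this purpose. Then $\Phi_\chi$ and $\Phi_\chi^\dagger$ have order $\eta-1$. By \eqref{MS} and \eqref{local}, if $\sigma$ has order $b$, then the $h$-norm of $\cR\sigma$ is $O(|\zeta|^{b-1})$.

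Define positive measures on $\cN_0$ by
\[
T_p(\zeta;\chi)=|\zeta|^{2(\Lambda_i)_{pp}/\kappa}\,\big\la e^{\kappa\cI}\phi\,\chi\,|(C_i^{-1}\xi)_p|^2\big\ra,\qquad T=\sum_pT_p .
\]
When \eqref{local} is applied to $T_p$, the derivative of the power of $|\zeta|$ cancels the term with $\Lambda_i$. The entries of a nonnegative matrix are bounded by its trace. Hence
\begin{equation}\label{transport}
|d_\zeta T_p(\zeta;\chi)|\le C|\zeta|^{\eta-1}\,T\big(\zeta;|\chi|+\kappa^{-1}|d\chi|\big).
\end{equation}

Fix a smooth area form $\varpi$ on $X_0$ of total mass $1$ which equals $|\zeta|^{\eta-2}d^2\zeta$ near the punctures. Define a measure on $\cN_0$ by $\sm(\chi)=\iint\sH_\kappa(\chi I_r)\,\varpi$. We claim that for compact sets $\cK\subset\operatorname{int}\cK'$ in $\cN_0$,
\begin{equation}\label{puncture}
T(\zeta;\cK)\le C\,\sm(\cK'),\qquad\sH_\kappa(1_{\cK}I_r)\le C|\zeta|^{-C/\kappa}\,\sm(\cK').
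\end{equation}
Indeed, any point of a fixed annulus can be joined to $\zeta$ by a path of bounded length in the metric $|\zeta|^{\eta-1}|d\zeta|$. Let $l$ be the length parameter. Use the test functions $f(\psi-Cl/\kappa)$, where $\psi$ is a bump function for $\cK$ supported in $\cK'$, and $f\geq0$ is nondecreasing, vanishes on $(-\infty,0]$ and equals $1$ on $[1/2,\infty)$. Their derivative in $l$ absorbs the term with $|d\chi|$ in \eqref{transport}. Gronwall's inequality and averaging over the annulus give the first estimate. The second follows from the first.

Now take $i=1$. We have $(\Lambda_1)_{rr}=(\lambda_0,\lambda_1)$, so $|\zeta|^{2(\Lambda_1)_{rr}/\kappa}\Pi$ tends to the factor $\Pi$ of the basic system as $\zeta\to0$. The densities of the $M_a$ converge as well. So the heavy flags converge in law to those of the basic system, and Proposition \ref{upper} with $R=1$ gives uniform integrability.

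When all $g_j$ lie in $N$, the last entry of $g_1^{-1}\xi$ is $1$. Then $(C_1^{-1}\xi)_r$ differs from $(C_1^{-1}g_1)_{rr}$ by a combination of the $(C_1^{-1}\xi)_p$ with $p<r$. These do not contribute to the limit of $T_r$, because the $T_p$ are bounded. The factor $\phi$ cancels $|(C_1^{-1}g_1)_{rr}|^2$, and so $T_r(\zeta;\cdot)\to\mu_\kappa$. Integrating \eqref{transport}, we obtain for smooth $\chi$ supported in $\cK$
\begin{equation}\label{fusion}
|T_r(\zeta;\chi)-\mu_\kappa(\chi)|\le C_\chi|\zeta|^\eta\,\sm(\cK'),\qquad\mu_\kappa(\cK)\le C\,\sm(\cK').
\end{equation}

The proof of \eqref{puncture} used only the values of $z_0$ in a fixed compact subset of $X_0$, where Proposition \ref{upper} applies. Together with Lemma \ref{lower} and \eqref{fusion}, this shows that for every sufficiently large compact set $\cK\subset\cN_0$
\begin{equation}\label{rough}
e^{-C\kappa\log^2\kappa}\le\sm(\cK)\le e^{C\kappa\log\kappa}.
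\end{equation}
Finally, if $\sigma\,d\bar z_0$ has order $\eta-1$, then \eqref{puncture} shows that the left side of \eqref{basic} integrates to $0$ over $X_0$.

\emph{Step 3: a Harnack inequality.} We claim that for every compact $\cK$ and every nonempty open $\cO$ in $\cN_0$,
\begin{equation}\label{harnack}
\sm(\cK)\le C\,\sm(\cO)\qquad\text{for all large }\kappa .
\end{equation}
We may assume that $\dim\cN_0>0$ and that $\cK$ satisfies \eqref{rough}. Choose a smooth real function $\psi$ such that $\cK'=\{\psi\geq0\}$ is compact, $\psi>2$ on $\cK$, and all critical points of $\psi$ in $\cK'$ lie in $\cO$. As in \cite{FI96}, it is obtained from a Morse function on a large connected domain by moving the critical points with a diffeomorphism.

Put $\Phi=\Phi_\psi$ and $c_\psi=\frac1r\iint\tr(\Phi^\dagger\Phi)\,d^2z_0$, and identify $\varpi$ with its density. There is a form $\sigma_1d\bar z_0$ of order $\eta-1$, smooth on $\cN_0$, such that
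\begin{equation}\label{primitive}
\text{the Hermitian part of }\nabla\sigma_1\text{ equals }c_\psi\varpi I_r-\Phi^\dagger\Phi .
\end{equation}
To see this, note that \eqref{primitive} asks for a primitive of a $2$-form with values in the flat bundle of Hermitian endomorphisms. Near the punctures the $2$-form has order $\eta-2$, and radial integration in the radially parallel frame $G_i^{-1}|\zeta|^{-W_i}$ gives a primitive of order $\eta-1$. The remainder has compact support. By irreducibility and Poincar\'e duality, the integral of the trace identifies $H^2_c$ of this flat bundle with $\RR$. That integral vanishes by the choice of $c_\psi$, so the remainder has a compactly supported primitive. As the dimension of $H^2_c$ is constant, the primitive can be chosen smoothly in the parameters.

Let $0\le\chi_0\le1$ be smooth, supported in $\{\psi>0\}$ away from the critical points, and equal to $1$ near $\{\psi\geq1\}\setminus\cO$. On its support $c_\psi\geq c$. Let $f>0$ be smooth, with $f(2)=1$ and with a logarithmic derivative $\tau=f'/f$ such that
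\[
\tau_1\le\tau\le\kappa^{3/2},\qquad\tau=\tau_1\ \text{on }[2,\infty),\qquad\tau=\kappa^{3/2}\ \text{on }(-\infty,3/2].
\]
The constant $\tau_1$ will be chosen below. Put
\[
\chi=\chi_0f(\psi),\qquad\mathcal A=\sm(\chi),\qquad\mathcal B=\sm\big(|d\chi_0|f(\psi)\big),
\]
and let $\mathsf p$ be the positive measure $\chi'\mapsto\iint\sH_\kappa(\chi'\Phi^\dagger\Phi)\,d^2z_0$. We have $\Phi_\chi=\chi\tau\Phi+f\Phi_{\chi_0}$.

Integrate \eqref{basic} with $\sigma=\Phi^\dagger$, and multiply by $\kappa$. Since $\nabla\Phi^\dagger=0$, the bounds of Step 2 give
\begin{equation}\label{first}
\mathsf p(\chi\tau)\le C(\mathcal A+\mathcal B).
\end{equation}
Next integrate \eqref{basic} with $\sigma=\sigma_1$, and take real parts. We have $|\sigma_1|_h^2\le C\varpi$, and therefore
\[
\frac\tau\kappa\,|\xi^*h\sigma_1\Phi\xi|\le\frac c2\,\varpi|\xi|_h^2+C\frac{\tau^2}{\kappa^2}\,|\Phi\xi|_h^2 .
\]
By \eqref{primitive} this gives
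\begin{equation}\label{second}
\frac c2\,\mathcal A\le C\,\mathsf p\Big(\chi\Big(1+\frac{\tau^2}{\kappa^2}\Big)\Big)+\frac C\kappa(\mathcal A+\mathcal B).
\end{equation}
The constants in \eqref{first} and \eqref{second} do not depend on $\tau_1$, and
\[
1+\tau^2/\kappa^2\le(\tau_1^{-1}+\kappa^{-1/2})\,\tau .
\]
For a fixed large $\tau_1$ and all large $\kappa$, the two inequalities imply $\mathcal A\le\mathcal B$. The function $f(\psi)$ is bounded independently of $\kappa$, and $d\chi_0$ is supported in $\cO\cup\{\psi<1\}$. Hence
\[
\sm(\cK)\le\sm(\cO)+\mathcal A\le C\,\sm(\cO)+Ce^{-\kappa^{3/2}/2}\,\sm(\cK').
\]
By \eqref{rough}, the last term is $o(\sm(\cK))$. This proves \eqref{harnack}.

\emph{Step 4: the limit for fixed marked points.} Fix a nonzero function $\chi_1\geq0$ in $C_c^\infty(\cN_0)$. By \eqref{harnack}, the measures $r\sH_\kappa/\sm(\chi_1)$ on $X_0\times\cN_0$ have weak limit points. By \eqref{puncture}, no mass escapes to the punctures.

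By \eqref{basic}, any limit point is a distribution with values in Hermitian endomorphisms which is parallel along $X_0$. The monodromy is irreducible, so it has the form $\sigma\mapsto\iint\!\int\tr\sigma\,d\mu'\,d^2z_0$, where $\mu'$ is a positive measure with $\mu'(\chi_1)=1$.

Now integrate \eqref{basic} with $\sigma=\Phi_\psi^\dagger$ for an arbitrary smooth $\psi$, multiply by $\kappa$, and pass to the limit. We get
\[
\int_{\cN_0}\Big(\iint\tr(\Phi_\psi^\dagger\Phi_\chi)\,d^2z_0-\chi\iint\tr(\cR\Phi_\psi^\dagger)\,d^2z_0\Big)d\mu'=0
\]
for all $\chi\in C_c^\infty(\cN_0)$. The first inner integral is a positive definite Hermitian pairing of the covectors $\partial\chi$ and $\partial\psi$. Since $\mu'$ is real, in local coordinates it satisfies $d\mu'=\theta\mu'$, where the smooth $1$-form $\theta$ does not depend on the limit point. Thus $\mu'$ is smooth, nowhere zero, and uniquely determined by its normalization. It depends smoothly on the marked points, because $\theta$ does.

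Average \eqref{fusion} over a small annulus, let $\kappa\to\infty$, and then shrink the annulus. In view of \eqref{MS}, this gives $r\mu_\kappa/\sm(\chi_1)\to\mu'$. Therefore both assertions of the theorem hold with $\mu_\kappa(\chi_1)$ and $\mu'$ in place of $C_\kappa$ and $\mu$. All constants above are locally uniform, so the argument applies along any convergent sequence of configurations of marked points. The convergence is therefore locally uniform.

\emph{Step 5: moving the marked points.} Apply \eqref{KZ} to $e^{\kappa\cI}\chi_1$, where $\chi_1$ is regarded as an invariant function of the flags which does not depend on the marked points. The terms of order $\kappa^2$ cancel by \eqref{dI}. What remains is
\[
\partial_{z_i}\mu_\kappa(\chi_1)=\mu_\kappa(\chi_2+\kappa^{-1}\chi_3),
\]
where $\chi_2$ and $\chi_3$ are smooth, compactly supported and independent of $\kappa$. By Step 4, $\partial_{z_i}\log\mu_\kappa(\chi_1)$ converges locally uniformly to the smooth function $\mu'(\chi_2)$.

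Let $C_\kappa$ be the value of $\mu_\kappa(\chi_1)$ at one configuration. Then $\mu_\kappa(\chi_1)/C_\kappa$ converges nearby to a smooth positive function, and we define $\mu$ as the product of this function and $\mu'$. The configuration space is connected, and by Step 4 the choice of $\chi_1$ may be changed from one neighborhood to the next. So the conclusion extends to all configurations.
\end{proof}

\subsection{Applications}
Theorem \ref{main2} recovers the classical action, the unitary connection and the Hamiltonians of its isomonodromic deformation from the quantum model.

\begin{corollary}\label{cor}
Let $F$ be a nonzero smooth function with compact support in $\cY\cap N^n$, extended to $G^n$ by \eqref{homog} for each $\kappa$. If $F\geq0$, then
\[
\lim_{\kappa\to\infty}\frac1\kappa\log\frac{\cZ(F)}{C_\kappa}=-\min_{\operatorname{supp}F}\cI .
\]
Moreover, regard $\cZ$ as a measure on $\cY\cap N^n$, and let $\tilde\mu$ be the product of $\mu$ and Haar measure. Then, in the sense of distributions, for $t\in\mathfrak n$,
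\[
-\frac{e^{\kappa\cI}}{\kappa C_\kappa}\,t^{(i)}\cZ\longrightarrow\tr(tA_i)\,\tilde\mu,\qquad-\frac{e^{\kappa\cI}}{\kappa C_\kappa}\,\frac{\partial\cZ}{\partial z_i}\longrightarrow\sum_{j\neq i,n}\frac{\tr(A_iA_j)}{z_i-z_j}\,\tilde\mu .
\]
\end{corollary}

\begin{proof}
By Theorem \ref{main2}, the positive measures $C_\kappa^{-1}e^{\kappa\cI}\cZ$ converge weakly to $\tilde\mu$, which has full support. This gives the first formula. The derivatives of these measures converge as distributions, so they tend to $0$ after division by $\kappa$. The other two formulas now follow from \eqref{dI}.
\end{proof}

\begin{remark}
The last two formulas are the analog for parabolic bundles of Polyakov's relation between Liouville correlation functions and accessory parameters. That the Knizhnik--Zamolodchikov equations formally reduce to the isomonodromy equations was observed by Reshetikhin \cite{Res92}. Theorem \ref{main2} shows that the positive solution $\cZ$ selects the solutions with unitary monodromy.
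\end{remark}

\begin{remark}
The random field $U$ is driven by the $r-1$ simple roots, while the classical action contains all $r(r-1)/2$ positive roots. Theorem \ref{main2} shows that the full action is nevertheless recovered in the limit, which justifies the renormalization prescription adopted in Section \ref{fields}.
\end{remark}

\end{document}
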